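# The self-repelling Brownian polymer converges to the true self-repelling motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional self-repelling Brownian polymer with a smooth, rapidly decaying interaction of positive type, started from its Gaussian stationary environment. We prove that under $t^{2/3}$ scaling it converges to the true self-repelling motion of Tóth and Werner, and that $EX_t^2\sim c\,t^{4/3}$. The best previous bounds were $t^{5/4}$ and $t^{3/2}$.

## 1. Introduction

Burdzy, Kulczycki and Schilling [BKS], following [BW, BBCH], study a process $X$ on the circle influenced by a memory $dS_t=W(X_t)\,dt$. They show that the stationary law of $(X,S)$ is the product of a uniform law and a Gaussian law. The next question is what such a memory does to the motion over long times.

The basic open case is the self-repelling Brownian polymer [APP, NRW, DR]. It lives on the line, and its memory is a whole function:
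$$dX_t=dB_t-\omega_t(X_t)\,dt,\qquad \partial_t\omega_t(y)=b'(y-X_t),\qquad X_0=0. \tag{1.1}$$
We assume:

**(H)** $b(x)=\int\rho(x+y)\cdot\rho(y)\,dy$ and $\bar b:=\int b>0$, where $\rho:\mathbb R\to\mathbb R^2$ is smooth and $|\rho^{(k)}(x)|\le C_ke^{-|x|^\nu}$ for some $\nu\in(0,1]$ and all $k$.

This includes Gaussian kernels. By the Boas–Kac theorem (see [EGR]), it also includes every $b\in C_c^\infty$ of positive type with $\bar b>0$.

Let $\mu$ be the law of the centred stationary Gaussian field with covariance $b$. Tarrès, Tóth and Valkó [TTV] proved that if $\omega_0\sim\mu$ is independent of $B$, then $\omega_t(X_t+\cdot)$ is stationary and ergodic.

### Previous results

Tóth and Werner [TW] constructed the true self-repelling motion and conjectured $t^{2/3}$ scaling for the polymer. In the stationary regime, [TTV] proved
$$t^{5/4}\lesssim EX_t^2\lesssim t^{3/2},$$
with the lower bound in the sense of Laplace transforms, and conjectured the order $t^{4/3}$. Giles and Gräfner [GG] extended these bounds to singular interactions. To my knowledge the exponents have not been improved, and no limit law was known.

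Limit theorems are known for lattice walks whose local times are exactly Markov in the space variable [T, TV, KP, KMMP]. The polymer has no such Ray–Knight property. Gaussian limits are known for the polymer in dimensions $d\ge3$ [HTV], and in $d=2$ at weak coupling [CG].

### The limit

We use the following construction; see [TW, §10], [D, §2], and [M] for complete proofs.

For $z\in\mathbb R^2$, let $\Lambda_z:\mathbb R\to\mathbb R$ be the curve through $z$ that follows the standard Brownian web to the right of $z$ and the dual web to the left. The dual web is a mirrored Brownian web, and its part on $(-\infty,0]$ is independent of the web on $[0,\infty)$. The curves $\Lambda_z$ are totally ordered. For $z=(x,y)$ with $y>0$, put
$$\mathcal Y_z=\Lambda_{(x,\Lambda_0(x)+y)}-\Lambda_0,\qquad \mathcal T(z)=\int_{\mathbb R}\mathcal Y_z .$$
The *stationary true self-repelling motion* is a continuous process $\mathcal X$ with $\mathcal X_{\mathcal T(x,y)}=x$ and
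$$\int_0^tf(\mathcal X_s)\,ds=\int_{\mathcal R_t}f(x)\,dx\,dy,\qquad \mathcal R_t=\{z:\mathcal T(z)<t\}. \tag{1.2}$$

### The result

**Theorem.** *Assume (H) and let $\omega_0\sim\mu$.*

1. *As $R\to\infty$, the process $(R^{-1}X_{R^{3/2}t})_{t\ge0}$ converges in law in $C[0,\infty)$ to $\bar b^{1/3}\mathcal X$.*
2. *As $t\to\infty$, $\;t^{-4/3}EX_t^2\to\bar b^{2/3}E\mathcal X_1^2\in(0,\infty)$.*

*Part 1 also holds for every initial law that is absolutely continuous with respect to $\mu$.*

For interactions satisfying (H), this proves the Tóth–Werner conjecture in the stationary regime, and the locally self-repelling case of [TTV, Conjecture 2]. I do not treat the initial condition $\omega_0\equiv0$, long-range interactions, or jump noise.

### Method

Fix the spatial scale $R$. Local times are then of order $\sqrt R$. We make the diffusivity enormous on short intervals, called *gates*, placed at spacing $K$. The pieces between gates decouple, and the gated process has an exact Ray–Knight structure.

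Section 3 shows that the gates do not affect the scaling limit if $K$ exceeds $\sqrt R$ by a power of $\log R$. On the other hand, each piece must lose its memory within local time $o(\sqrt R)$, and the usual $H_{-1}$ estimate gives only local time $K$. Section 4 improves that estimate by an arbitrary power of $\log K$, so both requirements can be met. Sections 5 and 6 find the limit of the gated process.

## 2. Auxiliary models

The process $aX_{t/a^2}$ is the stationary polymer with interaction $a^{-2}b(\cdot/a)$. So we may assume $\bar b=1$. Put
$$w=(\log R)^{2/\nu},\qquad N=\lfloor\sqrt R/w^6\rfloor,\qquad K=R/N\sim w^6\sqrt R .$$
Constants $c,C$ do not depend on $R$. A quantity is *negligible*, written $O(R^{-\infty})$, if it is $O(R^{-k})$ for every $k$.

Cut $\rho$ off smoothly so that it is supported in $[-w/2,w/2]$, and renormalize to keep $\bar b=1$. This changes $\rho$ negligibly in every Sobolev norm. In Sections 2–6, $b$ and $\mu$ denote the truncated kernel and its Gaussian law. Thus $b$ is even, is supported in $[-w,w]$, and has integral $1$. The norms $\|b\|_1$ and $\|b^{(k)}\|_\infty$ are bounded uniformly in $R$. "The polymer" always means the original process (1.1).

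Let $G_a=\{x:\operatorname{dist}(x,K\mathbb Z)\le aw\}$, $\sigma_1=w^3\sqrt R$ and $\sigma_2=e^R$. Choose smooth, even, $K$-periodic functions $\sigma\ge1$ and $0\le\chi\le1$, with $|\chi'|\le C$, such that:

- $\sigma=\sigma_2$ on $G_4$, $\ \sigma\ge\sigma_1$ on $G_8$, $\ \sigma\le\sigma_1$ off $G_5$, and $\sigma=1$ off $G_9$;
- $\chi=0$ on $G_2$, and $\chi=1$ off $G_3$.

Consider $\eta_t=(X_t,\omega_t)$ solving
$$dX_t=\sqrt{\sigma(X_t)}\,dB_t+\big(\tfrac12\sigma'-\chi\omega_t\big)(X_t)\,dt,\qquad \partial_t\omega_t=\beta_{X_t}, \tag{2.1}$$
where $\beta_x(y)=-\partial_x[\chi(x)b(y-x)]$. This is **Model 2**. In **Model 1** we replace $\chi$ by $1$. In **Model 0** we replace both $\chi$ and $\sigma$ by $1$.

We always take $\omega_0\sim\mu$, independent of $X_0$. We use three spaces:

- the line, with $X_0$ uniform on $[0,K]$;
- the circle of length $R_*=K\lfloor R^{10}\rfloor$, with $b$ periodized, $X_0$ uniform, and paths lifted to $\mathbb R$ when needed;
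- for Model 2 only, the *cell* $[0,K]$, with reflection at both ends.

Write $\partial=\partial_x$, and let $D_\beta$ be the derivative in $\omega$ in direction $\beta$. The generator is $\mathcal L=\mathcal S+\mathcal A$, where
$$\mathcal Sf=\tfrac12\partial(\sigma\partial f),\qquad \mathcal Af=-\chi(x)\omega(x)\partial f+D_{\beta_x}f .$$
On the circle or the cell, let $\pi=\text{uniform}\otimes\mu$. Gaussian integration by parts gives $\int D_{\beta_x}f\,d\mu=-\int(\chi\omega)'(x)f\,d\mu$. Hence $\int\mathcal Af\,d\pi=0$. The map $\check f(x,\omega)=f(x,-\omega)$ commutes with $\mathcal S$ and anticommutes with $\mathcal A$.

The next lemma extends the Yaglom reversibility used in [TTV].

**Lemma 2.1.** *On the circle or the cell, if $\eta_0\sim\pi$, then $(X_{t-s},-\omega_{t-s})_{s\le t}$ has the same law as $(\eta_s)_{s\le t}$. In particular, $\pi$ is invariant.*

*Proof.* Let $\mathbb Q$ be the stationary, reversible path law of the diffusion generated by $\mathcal S$. A path and $\omega_0$ determine $\omega_s$. Put $\phi_s=\chi\omega_s$. By Girsanov's theorem, the law of $(X,\omega_0)$ has density
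$$\exp\Big(-\int_0^t\frac{\phi_s}{\sigma}(X_s)\circ dX_s+\frac12\int_0^t\phi_s'(X_s)\,ds-\frac12\int_0^t\frac{\phi_s^2}{\sigma}(X_s)\,ds\Big)$$
with respect to $\mathbb Q\otimes\mu$. The Stratonovich integral is defined pathwise, through a spatial primitive of $\phi_s/\sigma$.

The involution $(X,\omega_0)\mapsto(X_{t-\cdot},-\omega_t)$ preserves the first and third terms and changes the sign of the second. For a fixed path, the Cameron–Martin factor of the shift $\omega_0\mapsto\omega_t$ is
$$\exp\Big(-\int_0^t\langle\omega_s,\beta_{X_s}\rangle_{\rm CM}\,ds\Big)=\exp\int_0^t\phi_s'(X_s)\,ds .$$
This exactly compensates the change of sign. ∎

**Lemma 2.2.** *The laws of $(X_s-X_0)_{s\le R^2}$ are at negligible total variation distance for each of the following pairs:*

*(a) any one model, on the line and on the circle;*

*(b) the polymer and Model 0;*

*(c) Models 1 and 2.*

*Proof.* (a) If $\Psi'=1/\sigma$, then $d\Psi(X)=\sigma^{-1/2}dB-(\chi\omega_t/\sigma)(X)\,dt$. Also $|x-x'|\le2|\Psi(x)-\Psi(x')|+Cw$. By stationarity, on the circle,
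$$\Big\|\sup_{s\le t}|X_s-X_0|\Big\|_{L^q}\le C_q(t+w).$$
By periodicity, the two laws agree until $|X-X_0|$ reaches $R_*/4$. This proves (a).

(b) Stationarity of the polymer gives in the same way
$$\Big\|\sup_{s\le t}|X_s|\Big\|_{L^q}\le C_q(t+1). \tag{2.2}$$
Build the original and truncated fields by convolution from the same white noise. Up to time $R^2$, and until the path leaves $[-R_*,R_*]$, the two drift functionals differ by an amount negligible in $L^2$. Apply Girsanov's theorem and Pinsker's inequality.

(c) Run Model 1 on the circle. Put $\phi_y(x)=(1-\chi(x))b(y-x)$ and $e_t(y)=\int_0^t\phi_y'(X_s)\,ds$. The two drift functionals differ by at most
$$|(1-\chi)\omega_t|(X_t)+\|e_t\|_\infty .$$
If $\Phi_y'=\phi_y$, Itô's formula gives
$$\tfrac12\sigma_2e_t(y)=\Phi_y(X_t)-\Phi_y(X_0)-\sqrt{\sigma_2}\int_0^t\phi_y(X_s)\,dB_s+\int_0^t(\phi_y\omega_s)(X_s)\,ds .$$
So $e_t(y)$ is negligible in $L^2$, uniformly in $y$ and $t\le R^2$. The same holds for $\partial_ye_t(y)$, and hence for $\|e_t\|_\infty$.

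The relative entropy is $\frac12E\int(\text{drift difference})^2/\sigma\,dt$. It is negligible, because $\sigma=\sigma_2$ wherever $\chi\ne1$. ∎

## 3. The gates do not affect the large scales

In this section we work on the circle, and $\|\cdot\|$ is the $L^2(\pi)$ norm.

**Proposition 3.1.** *Fix $n$ and $T$. Let $0=t_0<\dots<t_n=t\le TR^{3/2}$. Let $p_0,\dots,p_n\in(2\pi/R_*)\mathbb Z$ satisfy $\sum p_k=0$ and $|p_k|\le p\le1$. For Model $j\in\{0,1\}$, put*
$$\varphi_j=E^j\exp\Big(i\sum_kp_kX_{t_k}\Big),\qquad \Delta_j=1-\operatorname{Re}\varphi_j .$$
*Then*
$$|\varphi_0-\varphi_1|\le\frac Cw\sqrt{\Delta_0\,(\Delta_1+pw+p^2R)}+Cpw+O(R^{-\infty}).$$

*Proof.* The functions $u_s,v_s$ below are $C^2$ in $(x,\omega)$ for $\omega\in C^3$, with derivatives bounded by $C_R\exp(C_R\|\omega\|_{C^3})$. This follows by differentiating (2.1) in its initial data and applying Gronwall's lemma. By Fernique's theorem, these bounds justify the backward equations and the integrations by parts. They are not used quantitatively.

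**Step 1: interpolation.** Choose a smooth $\psi$ with $\psi'=0$ on $G_9$ and $|\psi'|+|\psi''|\le C$, such that $\psi(x)-x$ is $K$-periodic and $O(w)$. Put $f_k=e^{ip_k\psi}$ and
$$u_s(\eta)=E^0_\eta\prod_{t_k>s}e^{ip_kX_{t_k-s}},\qquad v_s(\eta)=E^1_\eta\prod_{t_k\le s}f_k(X_{s-t_k}).$$
Let $\Theta(s)=\int\check v_su_s\,d\pi$. Then $\Theta(0-)=\varphi_0$, and $\Theta(t)=\varphi_1+O(pw)$ by Lemma 2.1. The jumps of $\Theta$ at the times $t_k$ are $O(pw)$.

Models 0 and 1 have the same operator $\mathcal A$. Between the jumps, therefore,
$$\Theta'(s)=-\tfrac12\int(\sigma-1)\,\partial\check v_s\,\partial u_s\,d\pi . \tag{3.1}$$
The energy identities give
$$\mathcal E_u:=\int_0^t\|\partial u_s\|^2ds=1-\|u_{0-}\|^2\le2\Delta_0,$$
$$\mathcal E_v:=\int_0^t\|\sqrt\sigma\,\partial v_s\|^2ds=1-\|v_t\|^2\le2\Delta_1+Cpw .$$
Model 0 is translation invariant, so $\int|\partial u_s(x,\omega)|^2\mu(d\omega)$ does not depend on $x$. Thus
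$$\int_0^t\|1_{G_9}\partial u_s\|^2ds=\frac{18w}{K}\,\mathcal E_u .$$
Put $J_s=\sigma\partial v_s$. By (3.1) and the Cauchy–Schwarz inequality, it suffices to prove
$$\int_0^t\|J_s\|^2ds\le Cw^3\sqrt R\,(\mathcal E_v+p^2R)+O(R^{-\infty}). \tag{3.2}$$

**Step 2: the equation for $J$.** From now on everything refers to Model 1. The complement of $G_5$ contributes at most $\sigma_1\mathcal E_v$ to (3.2). Poincaré's inequality on each component of $G_6$ gives
$$\|1_{G_6}J\|^2\le C\|1_{G_6\setminus G_5}J\|^2+Cw^2\|1_{G_6}\partial J\|^2 .$$
Moreover,
$$\tfrac12\partial J=\mathcal Lv+\omega(x)\partial v-D_{\beta_x}v .$$
Put $y_*=w^2\sqrt R$. Then (3.2) follows from these three bounds:
$$\|\mathcal Lv_s\|\le Cp, \tag{3.3}$$
$$\int_0^t\|1_{G_6}\,\omega(x)\partial v_s\|^2ds\le w^2\mathcal E_v/\sigma_1+O(R^{-\infty}), \tag{3.4}$$
$$\int_0^t\|1_{G_6}D_{\beta_x}v_s\|^2ds\le Cy_*^2\mathcal E_v/\sigma_1+O(R^{-\infty}). \tag{3.5}$$

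**Step 3: proof of (3.3) and (3.4).** The norm $\|\mathcal Lv_s\|$ is nonincreasing between the times $t_k$. At $t_k$ use
$$\mathcal L(f_kv)=f_k\mathcal Lv+v\mathcal Lf_k+\sigma f_k'\partial v .$$
Here $|v|\le1$, $\|\mathcal Lf_k\|+\|\sigma f_k'\|_\infty\le Cp$, and $\|\partial v\|^2\le2\|\mathcal Lv\|$. Induction on $k$ gives (3.3).

Let $M$ be the martingale of conditional expectations of the product defining $v_s$. It is bounded by $1$, and
$$dM_r=\Pi_r\,(\sqrt\sigma\,\partial v_{s-r})(\eta_r)\,dB_r,\qquad|\Pi_r|=1, \tag{3.6}$$
where $\Pi_r$ is the product of the factors already observed.

Take $s=t$ and put $\omega^*=\sup_{r\le t}\|\omega_r\|_\infty$. By stationarity, the part of (3.4) where $|\omega(x)|>w$ is at most
$$E\big[(\omega^*)^21_{\{\omega^*>w\}}\langle M\rangle_t\big].$$
The Burkholder–Davis–Gundy inequality gives $E\langle M\rangle_t^2\le C$. Each $\omega_r$ has law $\mu$, and $|\partial_r\omega_r|\le C$, so $P(\omega^*>a)\le R^Ce^{-ca^2}$. Hence this part is negligible. On the rest, use $\sigma\ge\sigma_1$.

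**Step 4: time spent in a gate.** We claim that, outside an event of negligible probability, $X$ spends time at most $y_*$ in each component of $G_7$ during $[0,t]$.

Consider the component containing $0$. Let $\phi_1=e^{-|x|/(aw)}$, where $a$ is a constant so large that $b*\phi_1\ge\phi_1/2$. Let $\phi_2$ be the multiple of $e^{-|x|/R}$ with the same integral. Put $\Psi(x)=\int_0^x(\phi_2-\phi_1)$, so that $|\Psi(x)|\le Cwe^{-|x|/R}$.

Then $\int\Psi\omega_r$ is a centred Gaussian variable of variance at most $Cw^2R$, and
$$\frac d{dr}\int\Psi\omega_r=\big(b*(\phi_1-\phi_2)\big)(X_r)\ge c\,1_{\{|X_r|\le7w\}}-Cw/R .$$
Integrate over $[0,t]$. The occupation time exceeds $y_*$ with probability at most $Ce^{-cw^2}$. A union bound over the components proves the claim.

**Step 5: proof of (3.5).** Replacing $\omega_0$ by $\omega_0+\varepsilon\beta$ adds the drift $-\varepsilon\beta(X)$. By Girsanov's theorem,
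$$D_\beta v_s(\eta)=-E_\eta\Big[M_s\int_0^s(\beta\sigma^{-1/2})(X_r)\,dB_r\Big].$$
Put $g_s=1_{G_6}|D_{\beta_x}v_s|$ and $h_s=1_{G_7}|\partial v_s|$. Then $g_s\le C\sqrt t$. By (3.6), also
$$g_s(\eta)\le C\,E_\eta\int_0^s1_{\{X_0\sim X_r\}}\,h_{s-r}(\eta_r)\,dr, \tag{3.7}$$
where $\sim$ means lying in the same component of $G_7$.

Let $\Omega_r$ be the event that $X_0\sim X_r$ and that the time spent in this component during $[0,r]$ is at most $y_*$. This event is invariant under time reversal of $[0,r]$. Also $\int_0^t1_{\Omega_r}dr\le y_*$ for every path.

Multiply (3.7) by $g_s$ and integrate. By Step 4, the bound on $g_s$, and $\int\|h_s\|^2ds\le1$,
$$\int_0^t\|g_s\|^2ds\le C\iint_{0<r<s<t}E\big[g_s(\eta_0)h_{s-r}(\eta_r);\Omega_r\big]\,dr\,ds+O(R^{-\infty}).$$
Apply the Cauchy–Schwarz inequality. In the factor containing $h$, use Lemma 2.1 and the variables $(s-r,r)$. The double integral is then at most
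$$\Big(y_*\int_0^t\|g_s\|^2ds\Big)^{1/2}\Big(y_*\int_0^t\|h_s\|^2ds\Big)^{1/2}.$$
Since $\int\|h_s\|^2ds\le\mathcal E_v/\sigma_1$, we obtain (3.5). ∎

## 4. One cell

Let $\ell^-_t$ and $\ell^+_t$ be the occupation densities of the cell process at $0$ and $K$. The reflection term in the equation for $X$ is $\frac12\sigma_2(d\ell^--d\ell^+)$.

Let $\mathbf P$ be the law started from $X_0=0$ and $\omega_0\sim\mu$. Define
$$\tau(y)=\inf\{t:\ell^-_t>y\},\qquad F(y)=\ell^+_{\tau(y)} .$$
For a function $U$ of $\omega$, write $U(y)$ for $U(\omega_{\tau(y)})$. In this section $\|\cdot\|$ is the $L^2(\mu)$ norm.

### 4.1 Exact identities

**Lemma 4.1.** *Under $\mathbf P$, the time $\tau(y)$ is finite, and the process after $\tau(y)$ has law $\mathbf P$. The path $(X_{\tau(y)-s},-\omega_{\tau(y)-s})_{s\le\tau(y)}$ has the law of $(\eta_s)_{s\le\tau(y)}$. Moreover, for $f\ge0$,*
$$\mathbf EF(y)=y,\qquad \mathbf E\int_0^{\tau(y)}f(\eta_s)\,ds=y\int_0^K\!\!\int f\,d\mu\,dx,\qquad \mathbf P(F(y)>0)\le Cy. \tag{4.1}$$

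*Proof.* For the two-sided stationary cell process, $d\ell^\pm$ and $f(\eta_s)\,ds$ are stationary random measures. Their intensities are $1/K$ and $\int f\,d\pi$.

The invariant event $\{d\ell^-=0\}$ is determined by $\eta_0$ up to null sets, by the Markov property. By Girsanov's theorem, $\ell^-$ grows with positive probability from every state. So this event is null, and $d\ell^-$ has infinite mass on both half-lines.

By the occupation formula and the Markov property, the Palm law of $d\ell^-$, restricted to positive times, is $\mathbf P$. The Palm law of a diffuse stationary random measure is invariant under shifts by its inverse function [GH]. By Lemma 2.1, this Palm law is also invariant under reversal. The first assertions follow.

Campbell's formula shows that any jointly stationary random measure gives $[0,\tau(y)]$ a Palm mean equal to $Ky$ times its intensity. This gives the two identities in (4.1).

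Finally, let $\Phi$ increase smoothly from $0$ to $1$ on $[K/2,K/2+1]$. Optional stopping gives
$$\mathbf P(F(y)>0)\le\mathbf E\int_0^{\tau(y)}|\mathcal L\Phi|(\eta_s)\,ds\le Cy.\qquad∎$$

In particular, $F$ is nondecreasing and has stationary increments. It satisfies $F(0)=0$ and has no fixed discontinuities.

Put $Z=\int_w^{K-w}\omega$. The process $Z(y)$ is stationary, with centred Gaussian marginals of variance $K+O(w)$.

**Lemma 4.2.** *Uniformly in $y\le R^5$,*
$$\mathbf E\big|F(y)-y-Z(y)+Z(0)\big|=O(R^{-\infty}). \tag{4.2}$$
*Under $\mathbf P$ or the stationary law, outside an event of negligible probability,*
$$|\ell_t^+-\ell_t^-|\le3w\sqrt K\quad\text{and}\quad|t-K\ell_t^-|\le3wK^{3/2}\qquad\text{for all }t\le R^2. \tag{4.3}$$

*Proof.* Let $\psi(x)=1$ or $\psi(x)=K-x$, and put $Z^\psi=\int_w^{K-w}\psi\omega$. Since $b*\psi=\psi$, we have $\frac d{dt}Z^\psi(\omega_t)=-(\chi\psi)'(X_t)$.

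Apply Itô's formula to a primitive of $(1-\chi)\psi$, and divide by $\sigma_2/2$. This gives
$$\psi(K)\ell_t^+-\psi(0)\ell_t^--\psi'\,t=Z^\psi(\omega_t)-Z^\psi(\omega_0)+r_t ,$$
where every term of $r_t$ carries a factor $\sigma_2^{-1/2}$ or $\sigma_2^{-1}$. By Doob's inequality and (4.1), the supremum of $|r_t|$ over $[0,\tau(R^5)]$ has negligible mean. This proves (4.2).

The expected time in $[0,\tau(R^5)]$ during which $|Z^\psi|>\frac12w\sqrt K\,\psi(0)$ is negligible, by (4.1). So is the probability that this inequality holds at time $0$. The speed of $Z^\psi$ is at most $C\psi(0)$. Hence $|Z^\psi|\le w\sqrt K\psi(0)$ throughout, outside a negligible event.

The inequalities (4.3) then hold on $[0,\tau(R^5)]$, and the second one forces $\tau(R^5)>R^2$. In the stationary case, argue directly on $[0,R^2]$. ∎

### 4.2 Loss of memory

Put
$$\gamma(d)=K^{-1}\mathbf E[Z(0)Z(d)],\qquad \lambda=\sqrt R/\log^2R .$$

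**Proposition 4.3.** *For each $\varepsilon>0$ and all large $R$, the set $\{d\ge0:|\gamma(d)|>\varepsilon\}$ has Lebesgue measure at most $\lambda$.*

*Proof.* **Step 1: a spectral bound.** Let $g(x,\omega)$ be smooth in $x$ and polynomial in $\omega$. Suppose that it vanishes for $x\le10w$ and equals a deterministic constant for $x\ge K-10w$. Put
$$H_g(x)=\int_x^K\mathcal Ag\,dx',\qquad U=H_g(0),\qquad\Gamma=\int_0^K\big(\|\partial g\|^2+\|H_g\|^2\big)\,dx .$$
We claim that
$$\int_0^\infty\big(\mathbf E[U(0)U(y)]\big)^2dy\le C\,\Gamma\,\|U\|^2 . \tag{4.4}$$

We use the forward–backward martingale method of Lyons and Zheng. Let $\tilde g(x)=2\int_0^xH_g/\sigma$. Then
$$\mathcal S\tilde g=-\mathcal Ag,\qquad \tfrac12\sigma_2\,\partial\tilde g(0)=U,\qquad \partial\tilde g(K)=0 .$$
Both $g$ and $\tilde g$ vanish at $x=0$. For $\theta\in\mathbb R$, Itô's formula for $e^{i\theta\ell_s^-}(\tilde g+g)(\eta_s)$ therefore gives
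$$0=\int_0^ye^{i\theta a}U(a)\,da+\int_0^{\tau(y)}e^{i\theta\ell_s^-}(\mathcal Sg+\mathcal A\tilde g)(\eta_s)\,ds+M .$$
By (4.1), the martingale term satisfies $\mathbf E|M|^2\le Cy\Gamma$.

Now apply the same formula to $(\tilde g-g)^\vee$ along the reversed path of Lemma 4.1. Since
$$(\mathcal S-\mathcal A)(\tilde g-g)=-(\mathcal Sg+\mathcal A\tilde g),$$
we obtain the same identity with the opposite sign on the second integral, and with another martingale term obeying the same bound. Adding the two identities gives
$$\mathbf E\Big|\int_0^ye^{i\theta a}U(a)\,da\Big|^2\le Cy\Gamma\qquad\text{for all }y\text{ and }\theta .$$
So $U(\cdot)$ has a spectral density bounded by $C\Gamma$. Plancherel's theorem gives (4.4).

It now suffices to construct, for each fixed $n$, a function $g$ with
$$\Gamma\le C_nK^2/\log^nK,\qquad\|U-Z\|^2=o(K). \tag{4.5}$$
Indeed, $\gamma$ is then uniformly $o(1)$-close to a function whose squared $L^2$ norm is at most $C_nK/\log^nK$. For large $n$ this is $o(\lambda)$. In the rest of the proof, constants may depend on $n$.

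**Step 2: Wick calculus.** Let $\diamond$ denote the Wick product, and put $D_x=D_{b(\cdot-x)}$. The operator $D_x$ is a derivation for $\diamond$, and $\omega(x)V=\omega(x)\diamond V+D_xV$. If $g$ is supported where $\chi=1$, it follows that
$$\mathcal Ag=-\omega(x)\diamond\partial g-\partial(D_xg),$$
and hence
$$H_g(x)=D_xg(x)-\int_x^K\omega\diamond\partial g\,dx' . \tag{4.6}$$

The Wick product is a symmetrized tensor product. So for variables in homogeneous chaoses of bounded degree, $\|V\diamond W\|\le C\|V\|\|W\|$, and
$$\Big\|\int V(x)\diamond W(x)\,dx\Big\|^2\le C\iint\big|E[V(x)V(x')]\,E[W(x)W(x')]\big|\,dx\,dx' . \tag{4.7}$$

Put $a_1=K^{5^{-n-1}}$, $a_{j+1}=a_j^5$ and $s=K/a_1$. Note that $a_{n+1}=K^{1/5}$. Call a smooth family $V(x)$ of Wick polynomials of a fixed degree *$a$-regular* if it vanishes for $x\notin[s,K-s]$ and
$$\|V(x)\|^2\le CK,\qquad\|V'(x)\|^2\le Ca^2/K,\qquad\|D_xV(x)\|^2\le Ca .$$

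**Step 3: gaining one logarithm.** Let $V$ be $a$-regular, with $a\in\{a_1,\dots,a_n\}$. We construct $g$ and an $a^5$-regular family $V^+$ such that, for all $x\in[0,K]$,
$$\|V+H_g-V^+\|^2\le\frac{CK}a,\qquad\|V^+\|^2\le\frac{C\|V\|^2}{\log a},\qquad\|\partial g\|^2\le Ca^4 . \tag{4.8}$$

Let $r=K/a^3$. Choose a smooth even cutoff $0\le k\le1$ that equals $1$ on $[-r/a,r/a]$, is supported in $[-r,r]$, and satisfies $|k'(z)|\le C/(|z|\log a)$. Then
$$\int|z|\,k'(z)^2dz\le C/\log a,\qquad\int k'(z)^2dz\le Ca^4/K .$$
Define
$$W(x)=\int k(y-x)\,\omega(y)\,dy,\qquad Q(x)=-\iint_{y<x<y'}k'(y'-y)\;\omega(y)\diamond\omega(y')\,dy\,dy' .$$
Since $r/a>w$, we have $D_xW(x)=1$. Since $k'$ is odd, $Q'=\omega\diamond W'$. Using $\|b\|_1\le C$, we also have
$$\|W\|^2\le Cr,\qquad\|Q\|^2\le\frac C{\log a},\qquad\|W'\|^2+\|D_xQ(x')\|^2\le\frac{Ca^4}K .$$
By (4.7), $\|Q(x)-Q(x')\|^2\le C|x-x'|a^4/K$.

Take $g=-V\diamond W$. The last bound in (4.8) is immediate. By (4.6) and an integration by parts,
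$$V+H_g=-Q\diamond V-W\diamond D_xV+\int_x^K\omega\diamond W\diamond V'\,dx'-\int_x^KQ\diamond V'\,dx' .$$
The second term on the right has squared norm at most $Cra$. By (4.7), each of the two integrals has squared norm at most
$$Cr\int\|V'\|^2dx\le Cra^2=CK/a .$$
For the first integral this uses $\|b\|_1\le C$. For the second it uses that $Q(x)$ and $Q(x')$ are independent when $|x-x'|>3r$.

Let $\tilde Q$ be the mollification of $Q$ in $x$ at scale $K/a^5$, and put $V^+=-\tilde Q\diamond V$. Then
$$\|Q-\tilde Q\|^2\le C/a,\qquad\|\tilde Q'\|^2\le Ca^{10}/K^2 .$$
The bounds on $\|Q\|$ and $\|D_xQ\|$ also hold for $\tilde Q$. So $V^+$ is $a^5$-regular, and (4.8) holds.

**Step 4: iteration.** Let $0\le\phi\le1$ be smooth, supported in $[s,K-s]$, equal to $1$ on $[2s,K-2s]$, and satisfy $|\phi'|\le C/s$. Put $g_0=-\int_0^x\phi$. Then $H_{g_0}(x)=\int_x^K\phi\,\omega$.

Let $V_1$ be $\phi$ times the mollification of $H_{g_0}$ at scale $s$. We have $\|H_{g_0}(x)-H_{g_0}(x')\|^2\le C|x-x'|$ and $|D_xH_{g_0}(x')|\le C$. Therefore $V_1$ is $a_1$-regular, and
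$$\int_0^K\|H_{g_0}-V_1\|^2dx\le CKs,\qquad\|H_{g_0}(0)-Z\|^2\le Cs .$$

Apply Step 3 successively to obtain $g_j$ and $V_{j+1}=V_j^+$ for $1\le j\le n$. For $g=g_0+\dots+g_n$,
$$\big\|H_g-(H_{g_0}-V_1)-V_{n+1}\big\|^2\le CK/a_1,\qquad\|V_{n+1}\|^2\le CK/\log^nK ,$$
and $\|\partial g\|^2\le CK^{1/5}$. Since $V_1(0)=V_{n+1}(0)=0$, this proves (4.5). ∎

## 5. Compositions of cell maps

Let $(F_n,Z_n,\tau_n)_{n\ge1}$ be independent copies of $(F,Z,\tau)$. The distance between two orbits of the maps $F_n$ has the law of the Markov chain $d_{n+1}=F_n(d_n)$. This chain is a nonnegative martingale.

Proposition 4.3 allows a small set of distances at which two orbits move almost in parallel. We must show that the chain does not linger there.

Put $m(d)=\mathbf E|F(d)-d|$. Stationarity of increments gives
$$m(d+d')\le m(d)+m(d'),\qquad|m(d)-m(d')|\le m(|d-d'|)\le2|d-d'| .$$
For $d\le R^5$, equation (4.2) and the inequality $\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$ give
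$$m(d)\le C\sqrt K,\qquad K^{-1/2}\|Z(d)-Z(0)\|_2\le C\big(m(d)/\sqrt K\big)^{1/3}+o(1). \tag{5.1}$$
So there is $c_0>0$ such that $m(d)\le2c_0\sqrt K$ implies $\gamma(d)>1/2$. By Proposition 4.3,
$$\big|\{d\le R^5:m(d)\le2c_0\sqrt K\}\big|\le\lambda . \tag{5.2}$$

**Lemma 5.1.** *Let $1/R\le h\le R$ and $0<\kappa\le1/4$. For a Borel set $\Xi\subset[h,2h]$, put*
$$\Xi^\kappa=\bigcup_{d\in\Xi}\big(d-\kappa m(d),\,d+\kappa m(d)\big).$$
*From any starting point,*
$$E\,\#\{n:d_n\in\Xi\}\le\frac C{\kappa K}\big(h|\Xi^\kappa|+\lambda^2+h\lambda\log R\big).$$

*Proof.* Let $I=[h/2,3h]$, so that $\Xi^\kappa\subset I$. For integers $1\le j\le R^2$, put
$$I_j=\{d\in I:m(d)\le c_0\sqrt K/j\}.$$
Suppose that $d_*\in I_j$. The image of $I_j$ in $\mathbb R/d_*\mathbb Z$ has measure at least $|I_j|/6$.

The Raikov–Kneser inequality [Kn] states that nonempty compact subsets $A,A'$ of a circle satisfy $|A+A'|\ge\min(|A|+|A'|,\text{circumference})$. Hence the set
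$$\underbrace{I_j+\dots+I_j}_{j\text{ times}}+\{0,d_*,\dots,(j-1)d_*\}$$
has measure at least $j\min(d_*,\,j|I_j|/6)$. By subadditivity, $m\le2c_0\sqrt K$ on this set. So (5.2) gives
$$|I_j|\le6\lambda/j^2\qquad\text{for }2\lambda/h<j\le R^2 .$$

Take $j=\lfloor R^2\rfloor$ and use that $m$ is Lipschitz. It follows that $m\ge c\sqrt K/R^2$ on $I$. Summing over dyadic levels of $m$ now gives
$$K\int_{\Xi^\kappa}m^{-2}\le C\big(|\Xi^\kappa|+\lambda^2/h+\lambda\log R\big). \tag{5.3}$$
Here the levels $j>2\lambda/h$ contribute $C\lambda$ each. On the remaining set, $K/m^2\le C(1+\lambda^2/h^2)$.

Define the concave function
$$\Phi(d)=\int_{\Xi^\kappa}\min(d,a)\,m(a)^{-2}\,da .$$
Since $\mathbf EF(d)=d$,
$$\Phi(d)-\mathbf E\Phi(F(d))=\frac12\int_{\Xi^\kappa}\big(\mathbf E|F(d)-a|-|d-a|\big)\,m(a)^{-2}\,da .$$
The integrand is nonnegative. If $d\in\Xi$ and $|a-d|<\kappa m(d)$, the bracket is at least $m(d)/2$, and $m(a)\le3m(d)/2$. So the left side is at least $2\kappa/9$ for $d\in\Xi$.

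Sum along the chain. Since $0\le\Phi\le3h\int_{\Xi^\kappa}m^{-2}$, the lemma follows from (5.3). ∎

**Corollary 5.2.** *Fix $T$ and $0<\delta<1$. Uniformly in the starting point,*
$$E\sum_{n\le TN}|\gamma(d_n)|\,1_{\{\delta\le d_n/\sqrt R\le1/\delta\}}=o(N), \tag{5.4}$$
$$E\,\#\{n:0<d_n\le\delta\sqrt R\}\le(C\delta^2+o(1))N . \tag{5.5}$$

*Proof.* For (5.4), take $\Xi=[h,2h]\cap\{|\gamma|>\varepsilon\}$ for finitely many values $h\asymp\sqrt R$. By (5.1),
$$|\gamma(d)-\gamma(d')|\le C\big(|d-d'|/\sqrt K\big)^{1/3}+o(1).$$
So $\Xi^\kappa\subset\{|\gamma|>\varepsilon/2\}$ for small $\kappa=\kappa(\varepsilon)$. Proposition 4.3 and Lemma 5.1 bound the expected number of visits to $\Xi$ by $O(N/\log R)$. Now let $\varepsilon\to0$.

For (5.5), sum Lemma 5.1 with $\Xi=[h,2h]$ over dyadic $h$ from $1/R$ to $\delta\sqrt R$. The expected number of visits to $(0,1/R]$ is at most $2$, by the last bound in (4.1). ∎

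For rational $z=(x,y)$ with $x\ge0$ and $y>0$, define the *line from $z$* by
$$n_0=\max(1,\lceil xN\rceil),\qquad Y_{n_0}=y\sqrt R,\qquad Y_{n+1}=F_n(Y_n).$$
We rescale it by dividing $n$ by $N$ and $Y_n$ by $\sqrt R$.

**Proposition 5.3.** *The rescaled lines converge jointly in law, locally uniformly, to the curves $\mathcal Y_z|_{[x,\infty)}$.*

*Proof.* Take finitely many lines $Y^i$, together with $Y^0\equiv0$ started at $n=1$. Let $M^i$ be the partial sums of $Z_n(Y_n^i)$. Each $M^i$ is a Gaussian random walk with step variance $K+O(w)$, and all are martingales in one filtration. Their conditional step covariances are $K\gamma(|Y_n^i-Y_n^j|)$.

By Doob's inequality, all the lines stay below $R^5$ with probability tending to $1$. By (4.2), over $O(N)$ steps the increments of $Y^i$ then equal those of $M^i-M^0$, up to a total error tending to $0$ in probability.

The rescaled walks and their predictable covariations are tight. In any subsequential limit, the $M^i$ become standard Brownian motions in a common filtration. By (5.4), their covariations do not change while the corresponding lines are apart. The distance between two limiting lines is a nonnegative martingale, so it is absorbed at $0$.

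This is the martingale characterization of coalescing Brownian motions (compare [NT]), applied to the limits of $Y^i+M^0$. The limit of $M^0$ plays the role of $\Lambda_0$. ∎

## 6. The scaling limit of Model 2

Run Model 2 on the line. Observe it only while it is in $[nK,(n+1)K]$. By Tanaka's formula, this time-changed process solves the cell equation. It uses and changes only the field on $[nK+w,(n+1)K-w]$. These restrictions of $\omega_0$ are independent for different $n$.

Apply Knight's theorem [RY, Ch. V], conditionally on $\eta_0$. The Brownian motions driving the different cells are independent of each other and of $\eta_0$. If a cell is occupied only for a finite time, extend its Brownian motion independently. The cell equation has pathwise uniqueness, since its coefficients are Lipschitz functionals of the path.

We obtain independent cell processes. Those with $n\ge1$ have law $\mathbf P$. Those with $n\le-1$ have its mirror image. The cell $n=0$ is stationary.

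Use the cells $n\ge1$ to define the lines of Section 5. Use the cells $n\le-1$ to define mirrored lines running to the left. Together they converge to the outward parts of the curves $\mathcal Y_z$.

Let $L_t(n)$ be the occupation density of $X$ at $nK$. It is the current value of $\ell^-$ in cell $n$, and of $\ell^+$ in cell $n-1$. Almost surely, for every right line $Y$, all $t$, and all $n\ge n_0$,
$$\begin{aligned}L_t(n)\le Y_n&\ \Longrightarrow\ L_t(n+1)\le Y_{n+1},\\ L_t(n)\ge Y_n&\ \Longrightarrow\ L_t(n+1)\ge Y_{n+1}.\end{aligned} \tag{6.1}$$
The first implication follows from the definition of $F_n$. The second also uses $F_n(Y_n-)=F_n(Y_n)$ when $Y_n>0$. This holds almost surely, because $Y_n$ is independent of $F_n$. The mirrored statements hold on the left.

**Lemma 6.1.** *For each $T$,*
$$P\Big(\sup_{s\le TR^{3/2}}|X_s|>kR\Big)\le C_Te^{-ck},$$
*uniformly in large $R$.*

*Proof.* Let $Y$ be the line from $(0,1)$. By Proposition 5.3, there is $c_1>0$ with the following property. For each $\delta>0$ and all large $R$, with probability at least $c_1$,
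$$\min_{n\le N/4}Y_n\ge\sqrt R/2\qquad\text{and}\qquad Y_{\lfloor N/2\rfloor}\le\delta^2\sqrt R .$$
Given this event, Doob's inequality and (5.5) show that $Y_{N+1}>0$ has probability at most $\delta+C\delta^2+o(1)$. Fix a small $\delta$. By (4.3), the event
$$\Big\{Y_{N+1}=0,\quad\sum_{n=1}^N\tau_n(Y_n)\ge cR^{3/2}\Big\}$$
then has probability at least $c$.

This event depends only on the cells $1,\dots,N$. Suppose it occurs and $X$ has passed beyond $(N+1)K$ by time $t$. Then $L_t(N+1)>0$, and (6.1) gives $L_t(n)>Y_n$ for $1\le n\le N$. So $X$ has spent time at least $cR^{3/2}$ in these cells.

The analogous events for successive blocks of $N$ cells are independent. If $X$ crosses $k$ blocks by time $TR^{3/2}$, at most $T/c$ of the first $k$ events occur. This has exponentially small probability in $k$. The left side is symmetric. ∎

**Proposition 6.2.** *Put $X_s^R=R^{-1}(X_{R^{3/2}s}-X_0)$ in Model 2. Along any sequence $R\to\infty$, there is a coupling with $\mathcal X$ such that*
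$$\int_0^tf(X^R_s)\,ds\to\int_0^tf(\mathcal X_s)\,ds\quad\text{in probability}$$
*for all $t$ and all bounded continuous $f$.*

*Proof.* By Skorokhod's theorem, we may assume that all the rescaled lines converge almost surely. Fix $t$, and put
$$\ell^R(x)=R^{-1/2}L_{R^{3/2}t}(\lceil xN\rceil),\qquad\mathcal R^R=\{(x,y):0<y<\ell^R(x)\}.$$
Apply (4.3) in each visited cell. Since $w\sqrt K=o(\sqrt R)$, Lemma 6.1 gives
$$\int_0^tf(X_s^R)\,ds-\int_{\mathcal R^R}f(x)\,dx\,dy\to0$$
in probability. In particular, $|\mathcal R^R|\to t=|\mathcal R_t|$. By (1.2), it remains to prove that $|\mathcal R^R\triangle\mathcal R_t|\to0$ in probability.

*The sets $\mathcal R^R$ lie in a fixed large box with high probability.* Their width is controlled by Lemma 6.1. If $\ell^R(0+)\ge q$, then by (6.1), $\ell^R$ dominates the right line from $(0,q)$. For large $q$, the area under this line on $[0,1]$ exceeds $t+1$ with high probability. Hence $\ell^R(0+)<q$ with high probability, and then $\ell^R$ lies below that line. The left side is symmetric.

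*An order on points.* Let $z=(x,y)$ and $z'=(x',y')$, with $y,y'>0$ and with $x,x'$ nonzero and distinct. Write $z\prec z'$ in either of these cases:

- $x$ and $x'$ have the same sign, and some limiting line passes strictly above $z$ and strictly below $z'$;
- $x$ and $x'$ have opposite signs, and there are rationals $q<q'$ with $\mathcal Y_{(0,q)}(x)>y$ and $\mathcal Y_{(0,q')}(x')<y'$.

Since the web curves are totally ordered, $z\prec z'$ implies $\mathcal T(z)\le\mathcal T(z')$.

*For fixed $z,z'$, almost surely $z\prec z'$ or $z'\prec z$.* Suppose first that $0<x<x'$. Take two lines starting just to the left of $z$, one slightly above it and one slightly below. With probability close to $1$, they pass on opposite sides of $z$ and coalesce before $x'$. Almost surely they avoid $z'$. One of them then separates the two points. The case of two negative coordinates is symmetric.

For opposite signs, consider $\sup\{q:\mathcal Y_{(0,q)}(x)<y\}$ and the corresponding variable for $z'$. These variables are independent. They have no atoms, since $P(\mathcal Y_{(0,q)}(x)<y)$ decreases continuously from $1$ to $0$ in $q$. So they differ almost surely, and two rationals between them give the claim.

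*Conclusion.* By (6.1) and convergence of the lines,
$$P\big(z\prec z',\ z'\in\mathcal R^R,\ z\notin\mathcal R^R\big)\to0 .$$
For opposite signs we also use $\ell^R(0+)-\ell^R(0-)\to0$, which is (4.3) for cell $0$.

If $z\in\mathcal R_t$ and $z'\notin\mathcal R_t$, then $z'\prec z$ is impossible, so almost surely $z\prec z'$. Integrate over pairs $(z,z')$ in a large box. We obtain
$$|\mathcal R_t\setminus\mathcal R^R|\cdot|\mathcal R^R\setminus\mathcal R_t|\to0\quad\text{in probability}.$$
The difference of the two factors also tends to $0$. Hence both do. ∎

## 7. Proof of the Theorem

Write $E$ for expectation for the polymer, and $E^{(2)}$ for Model 2 on the line.

**Second moments.** Apply Proposition 3.1 with $n=1$, $t=R^{3/2}$ and $p_1=-p_0=p\sim R^{-7/4}$. By Lemmas 2.2 and 6.1,
$$\Delta_1=\tfrac12p^2E^{(2)}(X_t-X_0)^2+o(p^2R^2)=O(p^2R^2).$$
Also $pw+p^2R=o(p^2R^2)$. Proposition 3.1 therefore gives first $\Delta_0=O(p^2R^2)$, and then $\Delta_0=\Delta_1+o(p^2R^2)$.

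By (2.2), the event $p|X_t|>R^{-1/8}$ contributes negligibly to $EX_t^2$. So Lemma 2.2 gives
$$\Delta_0=\big(\tfrac12+o(1)\big)p^2EX_t^2+O(R^{-\infty}).$$
Consequently,
$$EX_t^2=E^{(2)}(X_t-X_0)^2+o(R^2),\qquad t=R^{3/2}. \tag{7.1}$$
In particular, $EX_t^2\le Ct^{4/3}$ for $t\ge1$.

**Tightness.** The polymer has stationary increments. Its linear interpolation $\tilde X$ at integer times therefore satisfies
$$E|\tilde X_t-\tilde X_s|^2\le C|t-s|^{4/3}\qquad\text{for all }s,t .$$
Kolmogorov's criterion gives tightness of the rescaled interpolations. By (2.2) and a union bound, $\sup_{s\le TR^{3/2}}|X_s-\tilde X_s|=o(R)$ in probability.

**Identification.** Let $\mathcal X'$ be a subsequential limit, and fix $q_1,\dots,q_n\in\mathbb R$. Apply Proposition 3.1 with $p_k$ equal to $q_k/R$ rounded to $(2\pi/R_*)\mathbb Z$, and $p_0=-\sum_{k\ge1}p_k$. The rounding has no effect in the limit. Together with Lemma 2.2, this gives, along the subsequence,
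$$E^{(2)}\prod_ke^{iq_kX^R_{s_k}}\to E\prod_ke^{iq_k\mathcal X'_{s_k}} . \tag{7.2}$$

Integrate over $(s_k)\in\prod_k[0,t_k]$. By Proposition 6.2, the integral of the left side converges to the corresponding integral for $\mathcal X$. The characteristic functions of $\mathcal X$ and $\mathcal X'$ are continuous in $(s_k)$, so they coincide. This proves part 1.

By (7.2), $X_1^R$ converges in law to $\mathcal X_1$ in Model 2. Lemma 6.1 gives convergence of its second moment. Then (7.1) proves part 2. The limit is positive, because $\mathcal X$ is self-similar and is not identically zero by (1.2).

**Absolutely continuous initial laws.** We use Eagleson's averaging argument. Let $g$ be the initial density with respect to $\mu$, let $\zeta_s=\omega_s(X_s+\cdot)$, and let $\Phi_R$ be a bounded Lipschitz functional of the rescaled polymer path.

A fixed time shift changes $\Phi_R$ by $o(1)$ in probability. By stationarity, for each fixed $S$,
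$$E[g(\zeta_0)\Phi_R]=E\Big[\Phi_R\,\frac1S\int_0^Sg(\zeta_s)\,ds\Big]+o(1).$$
By ergodicity, the average tends to $1$ in $L^1$ as $S\to\infty$. ∎
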